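\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rmd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\begin{document}

\title{The Threshold for Anomalous Dissipation in Steady Planar Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the moduli of continuity $\omega$ for which a steady incompressible flow on $\T^2$ can dissipate a passive scalar anomalously. For time dependent flows the dividing line is Osgood's condition. For steady planar flows we show that it is the convergence of $\int_0 \mathrm{d}r/\sqrt{r\omega(r)}$, and that the same integral decides uniqueness for the transport equation. When the integral converges, we construct a single flow under which every datum that is not a steady state dissipates anomalously in finite time, along the full limit of vanishing diffusivity. Finally, we prove that no bounded steady planar flow dissipates anomalously while the scalar remains uniformly H\"older continuous. The last two results address questions of Johansson and Sorella.
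\end{abstract}

\section{Introduction}

This paper concerns a diffusing scalar carried by a steady flow on $\T^2=\R^2/\mathbb Z^2$:
\begin{equation}\label{e:ad}
\partial_t\theta^\kappa+u\cdot\nabla\theta^\kappa=\kappa\Delta\theta^\kappa,\qquad \theta^\kappa(0)=\theta_0 .
\end{equation}
The velocity $u$ is bounded, divergence free and independent of time, and the datum $\theta_0\in L^2$ does not depend on the diffusivity $\kappa>0$. The energy lost up to time $T$ is
\begin{equation}\label{e:D}
D^\kappa(T):=\kappa\int_0^T|\nabla\theta^\kappa|_{L^2}^2\rmd t=\frac12|\theta_0|_{L^2}^2-\frac12|\theta^\kappa(T)|_{L^2}^2 .
\end{equation}
One speaks of anomalous dissipation when $D^\kappa(T)$ does not tend to zero with $\kappa$.

Drivas, Elgindi, Iyer and Jeong \cite{DEIJ} gave a deterministic example with a time dependent velocity, made of horizontal and vertical shears that reach arbitrarily small scales in finite time. The regularity needed for such examples is now understood. If the modulus of continuity $\omega$ of the velocity satisfies Osgood's condition $\int_0\mathrm{d}r/\omega(r)=\infty$, there is no anomalous dissipation. Liss, Luan and Tan \cite{LLT} recently showed that every concave modulus violating this condition admits a time dependent example.

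The problem for steady flows was posed by Elgindi and Liss \cite{EL}. It is most rigid in the plane, where particles are confined to the level sets of a stream function. Johansson and Sorella \cite{JS} constructed, for each $\alpha<1$, a steady field in $C^\alpha(\T^2)$ and a smooth datum with $\limsup_{\kappa\to0}D^\kappa(1)>0$. They asked whether one flow can dissipate every datum that is not a steady state, and whether the scalar can have the regularity predicted by Obukhov and Corrsin. To our knowledge, the exact regularity threshold for steady planar flows has also been unknown. We take up these three problems.

\subsection{Main Results}

A \emph{modulus} is a continuous, concave, nondecreasing function $\omega\colon[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. We write $u\in C^\omega$ if $|u(z)-u(z')|\le C\omega(|z-z'|)$ for some $C$. Our first result locates the threshold, both for \eqref{e:ad} and for the transport equation
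\begin{equation}\label{e:tr}
\partial_t\theta+u\cdot\nabla\theta=0 .
\end{equation}

\begin{theorem}[Sharp threshold]\label{t:sharp}
For a modulus $\omega$, the following are equivalent.
\begin{enumerate}
\item[(i)] The modulus satisfies
\begin{equation}\label{e:cond}
\int_0^1\frac{\mathrm{d}r}{\sqrt{r\,\omega(r)}}<\infty .
\end{equation}
\item[(ii)] There are a steady divergence free $u\in C^\omega(\T^2)$, a datum $\theta_0\in L^2$ and a time $T$ such that $\limsup_{\kappa\to0}D^\kappa(T)>0$.
\item[(iii)] There is a steady divergence free $u\in C^\omega(\T^2)$ for which \eqref{e:tr} has two different bounded weak solutions with the same datum.
\end{enumerate}
\end{theorem}

If $\omega(r)=r\log^p(1/r)$ near zero, then Osgood's condition fails for $p>1$, while \eqref{e:cond} holds only for $p>2$. So for $1<p\le2$, anomalous dissipation is possible for time dependent planar flows and impossible for steady ones.

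Under \eqref{e:cond} we prove considerably more than (ii).

\begin{theorem}[One flow for all non-steady data]\label{t:univ}
Let $\omega$ satisfy \eqref{e:cond}. There is a steady divergence free $u\in C^\omega(\T^2)$ with the following properties.
\begin{enumerate}
\item[(a)] For every $\theta_0\in L^2$ with $\dv(u\theta_0)\ne0$ there is $T<\infty$ such that
\begin{equation}\label{e:an}
\liminf_{\kappa\to0}D^\kappa(T)>0 .
\end{equation}
\item[(b)] If $\theta_0$ is real analytic and not constant, then \eqref{e:an} holds for every $T>0$.
\end{enumerate}
\end{theorem}

\begin{remark*}
Taking $p=3$ above gives one flow that lies in $C^\alpha$ for all $\alpha<1$. Part (a) answers the first question of \cite{JS} when the time is allowed to depend on the datum. We do not know whether a single time can serve all non-steady data in $L^2$; see Question~\ref{q:time}.
\end{remark*}

The second question of \cite{JS} has a negative answer. In Theorem~\ref{t:OC} we show that, for any bounded steady planar flow, a uniform bound on $\theta^\kappa$ in $L^2_tC^\beta_x$ with any $\beta>0$ excludes anomalous dissipation.

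\subsection{General Criterion for Anomalous Dissipation}

The idea behind our criterion comes from \cite{DEIJ}. If $D^\kappa(T)$ is small, then $\theta^\kappa$ behaves like an inviscid solution when paired with any function whose gradient is $O(\kappa^{-1/2})$. At the same time, it has almost no oscillation below the length $\sqrt\kappa$. These two facts are incompatible with a cascade that reaches the length $\sqrt\kappa$ in finite time while generating no larger gradients than it must.

In \cite{DEIJ} the last requirement is a balance between Sobolev norms of the inviscid solution. For a steady flow the cascade is laid out in space, and we impose the balance on the stream function and on a family of test functions.

Let $u$ be continuous, steady and divergence free, and suppose that it is smooth on $\Omega:=\{u\ne0\}$. For $z\in\Omega$, let $X_t(z)$, $0\le t<\tau(z)$, be the maximal forward trajectory in $\Omega$. Put $\ell_n:=3^{-n/2}$.

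\begin{proposition}\label{p:crit}
Suppose there are sets $E_n\subset\T^2$ and bounded Borel functions $\nu_m\ge0$, for $m,n\ge1$, with the following properties.
\begin{enumerate}
\item[(A1)] $E_n$ is a finite union of closed rectangles with disjoint interiors and with sides between $\ell_n/C$ and $C\ell_n$. On each of them the stream function of $u$ oscillates by at most $C\ell_n^2$.
\item[(A2)] For $n>m$ we have $\nu_m=0$ on $E_n$, and there is a Lipschitz function $\Psi_{m,n}\colon\T^2\to[0,1]$ with
\[
|\nabla\Psi_{m,n}|\le\frac{C_m}{\ell_n},\qquad
u\cdot\nabla\Psi_{m,n}=\nu_m\ \text{ a.e.\ outside }E_n,\qquad
\bigl|\{\Psi_{m,n}\ne0\}\setminus E_n\bigr|\le\eta_m,
\]
where $\eta_m\to0$ as $m\to\infty$.
\item[(A3)] For a.e.\ $z\in\Omega$ we have $\liminf_{m\to\infty}\int_0^{\tau(z)}\nu_m(X_t(z))\rmd t\ge1$.
\end{enumerate}
Let $\theta_0\in L^2$, and suppose $D^{\kappa_j}(T)\to0$ along some sequence $\kappa_j\to0$. Then for every $s\in(0,T)$,
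\[
\theta^{\kappa_j}(s)\to\theta_0\quad\text{in measure on }\{z\in\Omega:\tau(z)<T-s\}.
\]
\end{proposition}

Thus, in the absence of dissipation, the scalar must be independent of time on every trajectory that enters the cascade.

\subsection{Connections with the Sard Property}

Alberti, Bianchini and Crippa \cite{ABC14} characterized uniqueness for \eqref{e:tr} in the plane by a weak Sard property of the stream function $H$. It requires, roughly, that $H$ map the Lebesgue measure on its critical set to a singular measure. They also showed that it can fail for $H\in C^{1,\alpha}$ with any $\alpha<1$, refining a phenomenon that goes back to Whitney \cite{Whitney}. We use their uniqueness theorem as it stands. What we add is the sharp modulus under which the Sard property holds. For random steady fields, anomalous dissipation is excluded under other hypotheses in \cite{BBDM}.

Channels that branch onto a Cantor set of positive area appear in \cite{ABC14} and are the basis of \cite{JS}, where dissipation is proved by following stochastic trajectories. Our flow is of the same general kind. Its channels follow the two interlaced trees on either side of Peano's curve \cite{Peano}. This arrangement keeps incoming fluid away from outgoing fluid at every scale, which is what allows us to treat all small $\kappa$. For time dependent flows, dissipation of all sufficiently regular non-constant data was obtained in \cite{AV,EL}.

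The following heuristic explains the square root in \eqref{e:cond}. A network of channels that comes within $\ell$ of every point and has total area $\epsilon$ must have width about $\epsilon\ell$. If each channel carries flux $\ell^2$, the velocity gradient is about $\epsilon^{-2}$. The areas must be summable over dyadic scales, and this is \eqref{e:cond}.

\subsection{Notation and Plan of this Paper}

We write $\nabla^\perp=(\partial_2,-\partial_1)$, and call $H$ a stream function of $u$ where $u=\nabla^\perp H$. Two standard facts are used throughout.

First, every sequence $\kappa_j\to0$ has a subsequence along which $\theta^{\kappa_j}(t)\rightharpoonup\theta(t)$ in $L^2$ for every $t$. The limit is a weakly continuous weak solution of \eqref{e:tr} with $|\theta(t)|_{L^2}\le|\theta_0|_{L^2}$, and it is bounded if $\theta_0$ is. We call it a \emph{vanishing diffusivity limit}.

Second, if $u$ is smooth on $\Omega$, then $X_t$ preserves measure, and every weak solution satisfies
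\begin{equation}\label{e:char}
\theta(t,X_t(z))=\theta(0,z)\qquad\text{for a.e.\ $z$ with }\tau(z)>t .
\end{equation}

Proposition~\ref{p:crit} is proved in \S\ref{s:crit}. The flow is built in \S\ref{s:ex}, which ends with the proof of Theorem~\ref{t:univ}. Theorem~\ref{t:sharp} is proved in \S\ref{s:uniq}. In \S\ref{s:disc} we treat Obukhov--Corrsin regularity and state what remains open.

\section{Criterion for Anomalous Dissipation}\label{s:crit}

\subsection{Viscous Bounds at the Diffusive Scale}

We first show that the scalar cannot change in time on rectangles of size $\sqrt\kappa$ without dissipating.

\begin{lemma}\label{l:frozen}
Assume \emph{(A1)}, and let $\ell_n^2\le\kappa\le3\ell_n^2$ and $0<s<T$. Then
\[
\int_0^{T-s}|\theta^\kappa(t+s)-\theta^\kappa(t)|^2_{L^2(E_n)}\rmd t\le C(1+T^2)\,D^\kappa(T).
\]
\end{lemma}

\begin{proof}
For each rectangle $Q$ of $E_n$, choose a smooth $\phi_Q\ge0$, compactly supported in the interior of $Q$, with $\int\phi_Q=|Q|$, $\phi_Q\le C$ and $|\nabla\phi_Q|_{L^2}\le C$. Set $m_Q(t)=|Q|^{-1}\int\theta^\kappa(t)\phi_Q$. Poincar\'e's inequality gives
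\begin{equation}\label{e:poinc}
\sum_Q|\theta^\kappa-m_Q|^2_{L^2(Q)}\le C\kappa|\nabla\theta^\kappa|^2_{L^2}.
\end{equation}
Normalize the stream function on $Q$ so that $|H|\le C\ell_n^2\le C\kappa$. By \eqref{e:ad} and an integration by parts,
\[
|Q|\,m_Q'=\int\bigl(H\nabla^\perp\phi_Q-\kappa\nabla\phi_Q\bigr)\cdot\nabla\theta^\kappa .
\]
Hence $|Q||m_Q'|\le C\kappa|\nabla\theta^\kappa|_{L^2(Q)}$. Since $|Q|\ge\kappa/C$, this yields $\sum_Q|Q||m_Q'|^2\le C\kappa|\nabla\theta^\kappa|_{L^2}^2$, and so
\[
\sum_Q|Q|\,|m_Q(t+s)-m_Q(t)|^2\le CsD^\kappa(T).
\]
Combine this with \eqref{e:poinc} at the times $t$ and $t+s$, and integrate in $t$.
\end{proof}

\subsection{Comparison with the Inviscid Equation}

\begin{proof}[Proof of Proposition~\ref{p:crit}]
Fix $s\in(0,T)$. Write $\kappa=\kappa_j$ and $D=D^{\kappa_j}(T)$, and choose $n=n_j$ with $\ell_n^2\le\kappa\le3\ell_n^2$. The notation $o(1)$ refers to $j\to\infty$.

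Because $u$ is steady, $\vartheta(t):=\theta^\kappa(t+s)-\theta^\kappa(t)$ solves the equation in \eqref{e:ad} on $[0,T-s]$. Put
\[
w=\Phi(\vartheta),\qquad\Phi(\xi)=\frac{\xi^2}{1+\xi^2}.
\]
Then $0\le w\le\min(1,|\vartheta|)$ and $|\nabla w|\le|\nabla\vartheta|$. By Lemma~\ref{l:frozen},
\begin{equation}\label{e:small}
\int_0^{T-s}\Bigl(|w|_{L^1(E_n)}+\sqrt\kappa\,|\nabla w|_{L^2}\Bigr)\rmd t\le C\sqrt D=o(1).
\end{equation}
For Lipschitz $\Psi$ and $\zeta\in C_c^1([0,T-s))$, the chain rule gives
\begin{equation}\label{e:weak}
\iint w\,(\zeta'\Psi+\zeta\,u\cdot\nabla\Psi)+\zeta(0)\int w(0)\Psi
=\kappa\iint\zeta\bigl(\nabla w\cdot\nabla\Psi+\Phi''(\vartheta)|\nabla\vartheta|^2\Psi\bigr).
\end{equation}
The right side is $o(1)$ as long as $|\Psi|_{L^\infty}$ and $\sqrt\kappa\,|\nabla\Psi|_{L^\infty}$ remain bounded.

Pass to a subsequence along which $w\rightharpoonup\bar w$ and $w(0)\rightharpoonup\bar w_0$ weakly-$*$ in $L^\infty$. Taking $\Psi$ fixed in \eqref{e:weak} shows that $\bar w\ge0$ is a weak solution of \eqref{e:tr} with datum $\bar w_0$.

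Now fix $m$ and take $\Psi=\Psi_{m,n}$. For a rectangle $Q$ of $E_n$, normalize $H$ so that $|H|\le C\ell_n^2$ on $Q$. Integration by parts, followed by the trace inequality, gives
\[
\Bigl|\int_Qw\,\nabla^\perp H\cdot\nabla\Psi\Bigr|
\le C\ell_n^2|\nabla\Psi|_{L^\infty}\Bigl(\int_{\partial Q}w+\int_Q|\nabla w|\Bigr)
\le C\,C_m\Bigl(\int_Qw+\ell_n\int_Q|\nabla w|\Bigr).
\]
By \eqref{e:small}, the set $E_n$ therefore contributes $o(1)$ to the first integral in \eqref{e:weak}.

Let $T'<T-s$, and let $\zeta$ be nonincreasing and equal to $1$ on $[0,T']$. The term in \eqref{e:weak} containing $w(0)$ is nonnegative. Using (A2) and $w\le1$, we obtain
\[
\iint\zeta\,w\,\nu_m\le\int|\zeta'|\int_{\T^2\setminus E_n}w\Psi+o(1)\le\eta_m+o(1).
\]
Let $j\to\infty$ and apply \eqref{e:char} to $\bar w$. This gives
\[
\int_{\{\tau<T'\}}\bar w_0(z)\int_0^{\tau(z)}\nu_m(X_t(z))\rmd t\rmd z\le\int_0^{T'}\!\!\int\bar w\,\nu_m\le\eta_m .
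\]
By Fatou's lemma and (A3), $\bar w_0=0$ a.e.\ on $\{\tau<T'\}$, and hence on $\{\tau<T-s\}$. So the nonnegative functions $\Phi(\theta^{\kappa_j}(s)-\theta_0)$ tend to zero in $L^1$ of this set along our subsequence. The same argument applies to any subsequence, and the proposition follows.
\end{proof}

\section{Construction of the Example}\label{s:ex}

Assume \eqref{e:cond}. For a small $\delta>0$, define the channel widths $r_n$, $n\ge0$, by
\[
r_n\,\omega(r_n)=\delta\,3^{-n}.
\]
Since $\omega(r)$ is nondecreasing and $\omega(r)/r$ is nonincreasing, we have $\sqrt3\le r_n/r_{n+1}\le3$. Comparing each term with the integral over $[r_{n+1},r_n]$ gives
\[
\sum_n\frac{r_n}{\ell_n}=\sqrt\delta\sum_n\frac{r_n}{\sqrt{r_n\omega(r_n)}}\le C\sqrt\delta\int_0^{r_0}\frac{\mathrm{d}r}{\sqrt{r\omega(r)}} .
\]
Fix $\delta$ so that this sum is at most $1/100$. From now on constants may depend on $\delta$. Define
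\[
a_0=\frac12,\qquad b_0=\frac1{2\sqrt3},\qquad a_{n+1}=b_n-2r_n,\qquad b_{n+1}=\frac{a_n}3 .
\]
At each step the numbers $a_n/\ell_n$ and $\sqrt3\,b_n/\ell_n$ are exchanged, and one of them decreases by $2\sqrt3\,r_n/\ell_n$. Therefore
\begin{equation}\label{e:sizes}
0.46\,\ell_n\le a_n\le0.5\,\ell_n,\qquad 0.46\,\ell_n\le\sqrt3\,b_n\le0.5\,\ell_n,\qquad r_n\le0.01\,\ell_n .
\end{equation}
This is the only place where the construction uses \eqref{e:cond}.

\medskip
\emph{Cells.} Let $R_n=[0,a_n]\times[0,b_n]$, with coordinates $(x,y)$. When $n$ is understood, we write $a,b,r,r'$ for $a_n,b_n,r_n,r_{n+1}$. The \emph{inlet strip} of $R_n$ is $[0,a]\times[0,r]$, and its \emph{outlet strip} is $[0,a]\times[b-r,b]$.

The lines $x=a/3$ and $x=2a/3$ cut the rest of $R_n$ into three \emph{children}. From left to right, we identify them with $R_{n+1}$ by the coordinates
\begin{equation}\label{e:child}
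(x',y')=(y-r,\ x),\qquad (y-r,\ \tfrac{2a}3-x),\qquad (y-r,\ x-\tfrac{2a}3).
\end{equation}
Starting from $R_0\subset\T^2$ and iterating, we obtain $3^n$ \emph{cells} of generation $n$, each with its own coordinates and its own two strips. Let $E_n$ be their union and $K=\bigcap_nE_n$. The strips are horizontal in even generations and vertical in odd ones.

\medskip
\emph{Stream function.} Fix a smooth $\sigma\colon\R\to[0,1]$ with $\sigma=0$ on $(-\infty,\frac14]$, $\sigma'>0$ on $(\frac14,\frac34)$, and $\sigma(1-t)=1-\sigma(t)$. Let
\[
P(x)=\frac13\Bigl[\sigma\Bigl(1-\frac x{r'}\Bigr)+\sigma\Bigl(\frac{2a/3-x}{r'}\Bigr)+\sigma\Bigl(1-\frac{x-2a/3}{r'}\Bigr)\Bigr].
\]
This function descends from $1$ to $0$ in three steps, and vanishes for $x\ge2a/3+r'$.

Call a Lipschitz function $G\colon R_n\to[0,1]$ \emph{admissible} if
\[
G(x,0)=0,\qquad G(x,b)=1,\qquad G(0,y)=\sigma\Bigl(\frac yr\Bigr),\qquad G(a,y)=1-\sigma\Bigl(\frac{b-y}r\Bigr).
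\]
Given an admissible $G'$ on $R_{n+1}$, define $G$ on $R_n$ by
\begin{equation}\label{e:rec}
G=\begin{cases}
\sigma(y/r)\,P(x)&\text{on the inlet strip},\\[2pt]
1-\sigma((b-y)/r)\,P(a-x)&\text{on the outlet strip},\\[2pt]
1-\frac13G',\quad\frac13+\frac13G',\quad\frac13-\frac13G'&\text{on the three children, from left to right.}
\end{cases}
\end{equation}
The traces of the children equal $P(x)$ on $y=r$ and $1-P(a-x)$ on $y=b-r$. They equal $1,\frac23,\frac13,0$ on $x=0,\frac a3,\frac{2a}3,a$ respectively. So the pieces match, and $G$ is admissible.

On $R_N$, take the admissible function that is affine in $x$, and apply \eqref{e:rec} $N$ times. This gives a function $H^N$ on $R_0$. To close the streamlines, put
\[
H^N=\sigma\Bigl(\frac{y-\gamma(x)}{r_0}\Bigr)\qquad\text{on the \emph{return channel} }[\tfrac12,1]\times[0,b_0].
\]
Here $\gamma$ is smooth and nonincreasing, with $\gamma=b_0-r_0$ near $x=\frac12$ and $\gamma=0$ near $x=1$. Finally, put $H^N=1$ for $b_0\le y\le1$. Then $\nabla^\perp H^N$ is a bounded divergence free field on $\T^2$.

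For $M\ge N$ we have $H^M=H^N$ outside $E_N$, and $|\nabla H^M|\le C3^{-N}/r_N\le C\omega(r_N)$ on $E_N$. Hence $H^N\to H$ and $\nabla^\perp H^N\to u$ uniformly. The field $u=\nabla^\perp H$ is our example. It is divergence free and vanishes on $K$.

The signs in \eqref{e:rec} agree with the orientations of the maps \eqref{e:child}. Consequently, in the coordinates of any cell of generation $n$,
\begin{equation}\label{e:u}
u=3^{-n}\Bigl(\frac1r\,\sigma'\Bigl(\frac yr\Bigr)P(x),\ -\sigma\Bigl(\frac yr\Bigr)P'(x)\Bigr)\qquad\text{on the inlet strip},
\end{equation}
and $u(x,y)=u(a-x,b-y)$ on the outlet strip. Both components are nonnegative.

We call the segment $\{0\}\times[\frac r4,\frac{3r}4]$ the \emph{port} of the cell. Fluid enters the inlet strip through this port and leaves through the ports of the three children.

\subsection{Inviscid Bounds}

\begin{lemma}\label{l:reg}
The field $u$ belongs to $C^\omega(\T^2)$ and is smooth outside $K$. The sets $E_n$ satisfy \emph{(A1)}.
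\end{lemma}

\begin{proof}
Near each side of a strip, $H$ does not depend on the coordinate normal to that side. The same is true for the return channel. A point outside $K$ has a neighborhood that meets only finitely many strips, so $H$ is smooth there.

By \eqref{e:u}, on strips of generation $k$ we have
\[
|u|\le C\omega(r_k),\qquad|\nabla u|\le C\omega(r_k)/r_k .
\]
Suppose $r_{n+1}<d:=|z-z'|\le r_n$. Outside $E_{n+1}$ we have $|\nabla u|\le C\omega(r_n)/r_n\le C\omega(d)/d$. On $E_{n+1}$, including its boundary, we have $|u|\le C\omega(r_{n+1})\le C\omega(d)$. If the segment $[z,z']$ avoids $E_{n+1}$, the first bound gives $|u(z)-u(z')|\le C\omega(d)$. Otherwise, use the first bound from each endpoint up to the first point of $E_{n+1}$ on the segment, and then the second bound. Thus $u\in C^\omega$.

By \eqref{e:rec}, $H$ oscillates by $3^{-n}=\ell_n^2$ on each cell of generation $n$. Together with \eqref{e:sizes}, this is (A1).
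\end{proof}

For $h\in(0,1)$, let $\tau_m(h)$ be the integral of $1/|u|$,  with respect to arc length, over the part of $\{H=h\}\cap\Omega$ that lies in inlet strips of generation at least $m$. By the coarea formula,
\begin{equation}\label{e:tau}
\int_0^1\tau_m(h)\rmd h\le|E_m\setminus K|\longrightarrow0\qquad\text{as }m\to\infty .
\end{equation}

\begin{lemma}\label{l:traj}
For a.e.\ $z\in\Omega$ we have $\tau(z)<\infty$, and for every sufficiently large $m$ the trajectory of $z$ passes through the port of a cell of generation $m$. After doing so it remains in inlet strips of generation at least $m$.
\end{lemma}

\begin{proof}
Since $\nabla H\ne0$ on $\Omega$, we may discard any null set of values of $H$. So assume that $h=H(z)\in(0,1)$ is not a triadic rational and that $\tau_0(h)<\infty$.

In an inlet strip, the trajectory lies on a level set $\sigma(y/r)P(x)=g$ with $g\in(0,1)\setminus\{\frac13,\frac23\}$. If \eqref{e:u} vanished at a point of this set, we would have $\sigma'=P'=0$ there. This forces $\sigma=1$ and $P\in\{\frac13,\frac23\}$, which is impossible. The level set is compact and both components of $u$ are nonnegative, so $x+y$ increases at a rate bounded from below. The trajectory therefore leaves the strip in finite time, necessarily through the port of a child.

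By symmetry, a trajectory in an outlet strip leaves it in finite time for the outlet strip of the parent, or for the return channel if the generation is $0$. In the return channel its horizontal speed is a positive constant, and it reaches the port of $R_0$. This proves the assertions about ports.

The total time spent in inlet strips is at most $\tau_0(h)$. At the end of that time the trajectory converges to a point of $K$, where $u=0$. Hence $\tau(z)<\infty$.
\end{proof}

\subsection{Test Functions}

Let $A_n$ be the closure of the part of $\Omega$ that lies in inlet strips of generation less than $n$. Define $B_n$ in the same way with outlet strips. The channels in $A_n$ and $B_n$ can be much thinner than $\ell_n$. What matters is that the two families stay a distance comparable to $\ell_n$ apart.

\begin{lemma}\label{l:sep}
We have $\dist(A_n,B_n)\ge\ell_n/10$.
\end{lemma}

\begin{proof}
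Put $d=\ell_n/10$. For a cell $Q$ of generation $k\le n$, let $A(Q)$ and $B(Q)$ be the contributions to $A_n$ and $B_n$ from the strips of $Q$ and of its descendants. We show by downward induction on $k$ that, in the coordinates of $Q$:
\begin{itemize}
\item $A(Q)$ is at distance at least $d$ from the sides $x=a$ and $y=b$;
\item $B(Q)$ is at distance at least $d$ from the sides $x=0$ and $y=0$;
\item $\dist(A(Q),B(Q))\ge d$.
\end{itemize}
For $k=n$ both sets are empty. Let $k<n$.

The contribution of the inlet strip of $Q$ lies in $[0,\frac{2a}3+r']\times[0,r]$. By \eqref{e:sizes}, it is at distance at least $d$ from the side $x=a$ and from the outlet strip. Symmetrically, the contribution of the outlet strip is at distance at least $d$ from $x=0$ and from the inlet strip.

Let $Q'$ be a child. By \eqref{e:child} and the induction hypothesis,
\begin{align*}
&A(Q')\text{ is at distance at least $d$ from the lines }\ y=b-r,\quad x=a/3,\quad x=a;\\
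&B(Q')\text{ is at distance at least $d$ from the lines }\ y=r,\quad x=0,\quad x=2a/3.
\end{align*}
This proves the first two assertions. It also separates $A(Q')$ from the outlet strip and $B(Q')$ from the inlet strip.

It remains to compare $A(Q')$ with $B(Q'')$ for children $Q'$ and $Q''$. If $Q'=Q''$, use the induction hypothesis. Otherwise the two children lie on opposite sides of $x=a/3$ or of $x=2a/3$. In the first case $A(Q')$ is at distance at least $d$ from that line, and in the second case $B(Q'')$ is. This completes the induction, and $Q=R_0$ gives the lemma.
\end{proof}

\begin{lemma}\label{l:test}
Conditions \emph{(A2)} and \emph{(A3)} hold.
\end{lemma}

\begin{proof}
Let $m\ge1$. The compact set $A_m$ meets $E_m$ only along the ports of generation $m$, and the closure of the part of $\Omega$ in the return channel does not meet $E_m$. Just before it reaches one of these ports, the flow is perpendicular to $\partial E_m$ and points toward $E_m$. Indeed, in \eqref{e:u} we have $\sigma'(y/r)=0$ for $y\ge3r/4$.

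We can therefore choose $\delta_m\downarrow0$ so that the function
\[
\varrho_m:=\bigl(1-\dist(\cdot,E_m)/\delta_m\bigr)_+
\]
vanishes on the part of $\Omega$ in the return channel, and satisfies $u\cdot\nabla\varrho_m=|u|/\delta_m$ on $A_m\cap\{0<\varrho_m<1\}$. Let $\nu_m=|u|/\delta_m$ on this last set, and $\nu_m=0$ elsewhere. For $n>m$, define
\[
\chi_n=\min\bigl(1,\ 10\dist(\cdot,B_n)/\ell_n\bigr),\qquad\Psi_{m,n}=\varrho_m\chi_n .
\]
The gradient bound in (A2) is immediate. By Lemma~\ref{l:sep}, $\chi_n=1$ on $A_n$, while $\chi_n=0$ on $B_n$.

The set $\Omega\setminus E_n$ is covered by the return channel, $B_n$ and $A_n$. On its first two parts $\Psi_{m,n}=0$. On the third $\Psi_{m,n}=\varrho_m$, and $\varrho_m=1$ on $E_m$. Hence $u\cdot\nabla\Psi_{m,n}=\nu_m$ a.e.\ outside $E_n$. We may take $\eta_m=|\{\varrho_m>0\}\setminus K|$, which tends to zero because the sets $\{\varrho_m>0\}$ decrease to $K$. This proves (A2).

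Let $z$ be as in Lemma~\ref{l:traj}. Since $z\notin K$, we have $\varrho_m(z)=0$ for large $m$. On its way to a port of generation $m$, the trajectory crosses $A_m\cap\{0<\varrho_m<1\}$, and during this crossing $\varrho_m$ rises from $0$ to $1$. So the integral in (A3) is at least $1$.
\end{proof}

\subsection{Proof of Theorem \ref{t:univ}}

By Lemmas~\ref{l:reg} and~\ref{l:test}, Proposition~\ref{p:crit} applies to $u$.

\medskip
\emph{Part (a).} Suppose \eqref{e:an} fails for every $T$. Choose $\kappa_j\to0$ with $D^{\kappa_j}(j)\to0$, and let $\theta$ be a vanishing diffusivity limit along a subsequence. Since $\tau<\infty$ a.e.\ on $\Omega$, Proposition~\ref{p:crit} gives $\theta(s)=\theta_0$ a.e.\ on $\Omega$ for every $s>0$. That is, $u\theta(s)=u\theta_0$. Equation \eqref{e:tr} then reads
\[
\theta(t)=\theta_0-t\dv(u\theta_0).
\]
The left side is bounded in $L^2$ for all $t\ge0$, so $\dv(u\theta_0)=0$.

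\medskip
\emph{Part (b).} Let $\theta_0$ be real analytic, suppose $D^{\kappa_j}(T)\to0$ for some $T>0$ and $\kappa_j\to0$, and let $\theta$ be a corresponding limit. If $s<\tau(z)<T$, then $\tau(X_s(z))<T-s$. So Proposition~\ref{p:crit} and \eqref{e:char} give
\[
\theta_0(X_s(z))=\theta(s,X_s(z))=\theta_0(z)\qquad\text{for a.e.\ $z$ with }s<\tau(z)<T .
\]
Letting $s\to0$ along a sequence, we find that $u\cdot\nabla\theta_0=0$ a.e.\ on $\{\tau<T\}$.

By \eqref{e:tau}, for every large $m$ we have $\tau_m(h)<T$ on a set of $h$ of positive measure. Hence $\{\tau<T\}$ has positive measure in the portions $\{x\le r'/4\}$ of the inlet strips of generation $m$. On these portions $P'=0$, so $u$ is horizontal if $m$ is even and vertical if $m$ is odd. It follows that $\partial_1\theta_0$ and $\partial_2\theta_0$ each vanish on a set of positive measure. Being analytic, they vanish identically, and $\theta_0$ is constant.\hfill$\square$

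\section{Uniqueness of Weak Solutions}\label{s:uniq}

In this section we show that the construction cannot be improved, and prove Theorem~\ref{t:sharp}. We use the following consequence of \cite[Theorem 4.7]{ABC14}.

\begin{quote}
\emph{Let $H\colon\R^2\to\R$ be Lipschitz and compactly supported. Suppose that the image under $H$ of the Lebesgue measure on $\{\nabla H=0\}$ is concentrated on a Lebesgue null set. Then bounded weak solutions of the transport equation with velocity $\nabla^\perp H$ are determined by their initial data.}
\end{quote}

\begin{lemma}\label{l:sard}
Suppose \eqref{e:cond} fails. Let $H\in C^1(\R^2)$ be compactly supported, with $\nabla H\in C^\omega$, and put $S=\{\nabla H=0\}$. Then there is a null set $N\subset\R$ such that $H(z)\in N$ for a.e.\ $z\in S$.
\end{lemma}

\begin{proof}
Normalize $H$ so that $|\nabla H(z)-\nabla H(z')|\le\omega(|z-z'|)$. For large $k$, define $s_k$ by $\omega(s_k)=2^{-k}$. Concavity gives $s_{k+1}\le s_k/2$. Put
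\[
\rho_k=\sqrt{s_k\,\omega(s_k)},\qquad W_k=\frac{s_k}{\rho_k}.
\]
The integral in \eqref{e:cond} over $[s_{k+1},s_k]$ is at most $2\sqrt2\,W_k$, so $\sum_kW_k=\infty$.

For $z\in S$ and a unit vector $e$, let
\[
M_k(z,e)=\sup\Bigl\{\min\Bigl(1,\frac{|H(z+te)-H(z)|}{\rho_k^2}\Bigr):\ 0\le t\le\rho_k,\ z+te\in S\Bigr\}.
\]
Fix a line $L$ parallel to $e$. The set $L\setminus S$ is a union of disjoint bounded open intervals $I$, and $H$ changes by at most $|I|\,\omega(|I|)$ across each of them. Since $\nabla H=0$ on $S$, it follows that for $z\in L\cap S$,
\[
M_k(z,e)\le\sum_{I\subset[z,\,z+\rho_ke]}\min\Bigl(1,\frac{|I|\,\omega(|I|)}{\rho_k^2}\Bigr).
\]
A given $I$ occurs in this sum for a set of $z$ of length at most $\rho_k$. Therefore
\[
\sum_kW_k\int_{L\cap S}M_k(z,e)\rmd z\le\sum_I\sum_k\min\Bigl(s_k,\ |I|\,\frac{\omega(|I|)}{\omega(s_k)}\Bigr)\le4\sum_I|I| .
\]
For the last step, use the first entry of the minimum when $s_k\le|I|$ and the second when $s_k>|I|$. Each of the two resulting series is dominated by a geometric series with sum $2|I|$.

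Integrating over $L$ and $e$, we get
\[
\int_S\sum_kW_k\int_{\mathbb S^1}M_k(z,e)\rmd e\rmd z\le8\pi\,|\R^2\setminus S|<\infty .
\]
Since $\sum_kW_k=\infty$, for a.e.\ $z\in S$ there is a subsequence along which $\int_{\mathbb S^1}M_k(z,e)\rmd e\to0$.

Let $B$ be an open ball, and let $\mu$ be the image under $H$ of the Lebesgue measure on $S\cap B$. Let $z\in S\cap B$ be a density point of $S$ with the property above, and let $\eta\in(0,1)$. Along the subsequence, the set of directions with $M_k(z,e)\ge\eta$ has measure tending to zero. Hence
\[
\mu\bigl([H(z)-\eta\rho_k^2,\ H(z)+\eta\rho_k^2]\bigr)\ge(\pi-o(1))\,\rho_k^2 .
\]
As $\eta$ is arbitrary, $\mu$ has infinite upper density at $H(z)$. For a finite measure on $\R$, such points form a Lebesgue null set. Taking a countable union over balls completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
The implication (i)$\Rightarrow$(ii) is contained in Theorem~\ref{t:univ}.

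\medskip
\emph{(ii)$\Rightarrow$(iii).} We use time reversal, as in \cite{DEIJ}; see also \cite{Rowan}. The quantity $D^\kappa(T)^{1/2}$ is a seminorm in $\theta_0$, bounded by $|\theta_0|_{L^2}$. So we may assume that $\theta_0$ is bounded. By \eqref{e:D} and weak lower semicontinuity, some vanishing diffusivity limit satisfies $|\theta(T)|_{L^2}<|\theta_0|_{L^2}$.

The function $\theta(T-t)$ is a bounded weak solution for the velocity $-u$, and its norm at time $T$ exceeds its initial norm. A vanishing diffusivity limit for $-u$ with the same datum cannot have this property. The two solutions are therefore different.

\medskip
\emph{(iii)$\Rightarrow$(i).} Suppose \eqref{e:cond} fails. Let $u\in C^\omega$ be steady and divergence free, and let $\theta$ be a bounded weak solution on $[0,T]$ with zero datum. We must show that $\theta=0$.

Lift everything to $\R^2$, and write $u=\nabla^\perp H$ with $H(0)=0$. Let $\phi$ be smooth, equal to $1$ on the ball $B(0,1)$ and supported in $B(0,2)$. For $R\ge1$, put
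\[
\tilde u=\nabla^\perp\bigl(\phi(\cdot/2R)\,H\bigr),\qquad\tilde\theta=\phi(\cdot/R)\,\theta .
\]
Then $\tilde u\in C^\omega$, and $|\tilde u|\le V$ with $V$ independent of $R$. The function $\tilde\theta$ solves the transport equation with velocity $\tilde u$, zero datum, and a bounded source that vanishes on $B(0,R)$.

Mollifying $\tilde u$ and passing to a weak limit gives a bounded solution of the same problem that vanishes on $B(0,R-Vt)$ at time $t$. By Lemma~\ref{l:sard} and the uniqueness theorem quoted above, this solution equals $\tilde\theta$. Since $R$ is arbitrary, $\theta=0$.
\end{proof}

\section{Discussion: Obukhov--Corrsin Theory}\label{s:disc}

The theory of Obukhov \cite{Obukhov} and Corrsin \cite{Corrsin} predicts that a $C^\alpha$ velocity can dissipate a scalar which remains bounded in $C^\beta$, provided $\alpha+2\beta<1$. Colombo, Crippa and Sorella \cite{CCS} realized this whole range with time dependent planar flows, the scalar being bounded in $L^2_tC^\beta_x$. See \cite{EL,BSW} for later developments. The corresponding problem for steady planar flows is left open in \cite[\S1]{JS}. In fact no exponent $\beta>0$ is attainable.

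\begin{theorem}[No H\"older regularity]\label{t:OC}
Let $u\in L^\infty(\T^2)$ be steady and divergence free, let $\theta_0\in L^2$, and let $\kappa_j\to0$. If $\theta^{\kappa_j}$ is bounded in $L^2(0,T;C^\beta(\T^2))$ for some $\beta>0$, then $D^{\kappa_j}(T)\to0$.
\end{theorem}

The proof rests on a chain rule for continuous functions. It follows the method of \cite{ABC14} and is close to results of Bianchini and Gusev \cite{BG}; we include the argument for completeness.

We need the following structure theorem \cite[Theorem 2.5]{ABC13}. Let $H\colon\R^2\to\R$ be Lipschitz and compactly supported. Then for a.e.\ $h$, the level set $\Gamma_h=\{H=h\}$ has finite length. Up to a set of zero length, it is the union of countably many of its connected components. Each of these is a simple closed curve, with an arc length parametrization whose derivative is $\mathbf t:=\nabla^\perp H/|\nabla H|$ almost everywhere.

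\begin{lemma}\label{l:chain}
Let $u\in L^\infty(\T^2)$ be divergence free, let $g$ be continuous, and suppose that $f:=\dv(ug)\in L^1$. Then $\int fg=0$.
\end{lemma}

\begin{proof}
Choose smooth functions $\phi_i$, supported in small discs, with $\sum_i\phi_i^2=1$. Then $\sum_i\int\phi_ig\,\dv(u\phi_ig)=\int fg$. So it suffices to treat compactly supported $g$ on $\R^2$, with $u=\nabla^\perp H$ and $H$ Lipschitz and compactly supported.

For $\phi\in C_c^1$ and $F\in C^1(\R)$, testing the equation with $F(H)\phi$ gives
\[
\int F(H)\,g\,u\cdot\nabla\phi=-\int F(H)\,f\phi .
\]
By a monotone class argument, this holds for all bounded Borel $F$. If $F$ is the indicator of a null set, the left side vanishes by the coarea formula. So the image of $|f|\rmd z$ under $H$ is absolutely continuous, and we can disintegrate $f\rmd z=\int\mu_h\rmd h$ into finite signed measures $\mu_h$ on $\Gamma_h$. The coarea formula and the separability of $C_c^1$ then show that, for a.e.\ $h$,
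\begin{equation}\label{e:level}
\int_{\Gamma_h}g\,\mathbf t\cdot\nabla\phi\rmd\mathcal H^1=-\int_{\Gamma_h}\phi\rmd\mu_h\qquad\text{for all }\phi\in C_c^1 .
\end{equation}

Fix such an $h\ne0$ for which the structure theorem holds. In \eqref{e:level} we may replace $\Gamma_h$ by any relatively open and closed subset, by multiplying $\phi$ by a cutoff that is locally constant near $\Gamma_h$. Each component of the compact set $\Gamma_h$ is a decreasing countable intersection of such subsets. Hence \eqref{e:level} holds separately on each of the closed curves. By subtraction it holds on the remainder of $\Gamma_h$, which has zero length. So $\mu_h$ vanishes on that remainder.

Let $\gamma\colon[0,L]\to\Gamma$ parametrize one of the curves, and put $M(s)=\mu_h(\gamma([0,s)))$. Taking $\phi=1$ near $\Gamma$ shows that $M(L)=0$. An integration by parts turns \eqref{e:level} into
\[
\int_0^L(g\circ\gamma-M)\,(\phi\circ\gamma)'\rmd s=0\qquad\text{for all }\phi\in C_c^1 .
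\]
Thus the vector measure with density $(g\circ\gamma-M)\gamma'$ on $\Gamma$ is divergence free. Its stream function is constant on each of the two components of $\R^2\setminus\Gamma$. By Green's formula, $g\circ\gamma-M$ is constant almost everywhere.

It follows that $g\circ\gamma$ is a continuous periodic function of bounded variation whose derivative is $\mu_h$. Therefore $\int_\Gamma g\rmd\mu_h=\frac12\oint\mathrm{d}(g^2)=0$. Summing over the curves and integrating in $h$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:OC}]
It is enough to prove the conclusion along a subsequence of any given subsequence. The time derivatives of $\theta^{\kappa_j}$ are bounded in $L^2_tH^{-2}_x$. By the Aubin--Lions lemma, we may assume that $\theta^{\kappa_j}(t)\to\theta(t)$ strongly in $L^2$ for a.e.\ $t$, where $\theta$ is a vanishing diffusivity limit and $\theta\in L^2_tC^0_x$.

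Let $\theta_\epsilon$ be a mollification of $\theta$ in time alone. Because $u$ is steady, $\dv(u\theta_\epsilon)=-\partial_t\theta_\epsilon$. By Lemma~\ref{l:chain}, $|\theta_\epsilon(t)|_{L^2}$ is independent of $t$. Hence $|\theta(t)|_{L^2}$ equals a constant for a.e.\ $t$. This constant is at most $|\theta_0|_{L^2}$, and weak continuity at $t=0$ shows that it is at least $|\theta_0|_{L^2}$. By \eqref{e:D} and the monotonicity of $D^\kappa$, we conclude that $D^{\kappa_j}(t)\to0$ for every $t<T$.

It remains to exclude dissipation at the endpoint. The function $\theta^\kappa(\cdot+s)-\theta^\kappa$ solves \eqref{e:ad} with datum $\theta^\kappa(s)-\theta_0$. So
\[
\bigl(D^\kappa(T)-D^\kappa(s)\bigr)^{1/2}\le D^\kappa(T-s)^{1/2}+|\theta^\kappa(s)-\theta_0|_{L^2}.
\]
Thus $\limsup_jD^{\kappa_j}(T)\le|\theta(s)-\theta_0|_{L^2}^2$ for a.e.\ $s$. Let $s\to0$ through times at which $|\theta(s)|_{L^2}=|\theta_0|_{L^2}$. By weak continuity the right side tends to zero.
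\end{proof}

We end with the part of the first question of \cite{JS} that our construction does not reach. The flow of \S\ref{s:ex} has arbitrarily slow trajectories near the walls of its channels, and a datum supported on them takes a long time to arrive at $K$. This is why the time in Theorem~\ref{t:univ}(a) depends on the datum.

\begin{question}\label{q:time}
Is there a continuous, nonzero, steady divergence free field on $\T^2$ such that $\liminf_{\kappa\to0}D^\kappa(1)>0$ for every $\theta_0\in L^2$ with $\dv(u\theta_0)\ne0$?
\end{question}

\begin{thebibliography}{99}
\bibitem{ABC13} G.~Alberti, S.~Bianchini and G.~Crippa, Structure of level sets and Sard-type properties of Lipschitz maps, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 12 (2013), 863--902.
\bibitem{ABC14} G.~Alberti, S.~Bianchini and G.~Crippa, A uniqueness result for the continuity equation in two dimensions, \emph{J. Eur. Math. Soc.} 16 (2014), 201--234.
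\bibitem{AV} S.~Armstrong and V.~Vicol, Anomalous diffusion by fractal homogenization, \emph{Ann. PDE} 11 (2025).
\bibitem{BBDM} M.~Bagnara, D.~W.~Boutros, C.~De~Lellis and S.~Mayboroda, Regularity thresholds for anomalous dissipation and related phenomena in passive scalars, arXiv:2603.11466.
\bibitem{BG} S.~Bianchini and N.~A.~Gusev, Steady nearly incompressible vector fields in two-dimension: chain rule and renormalization, \emph{Arch. Ration. Mech. Anal.} 222 (2016), 451--505.
\bibitem{BSW} J.~Burczak, L.~Sz\'ekelyhidi, Jr. and B.~Wu, Scalar anomalous dissipation and optimal regularity via iterated homogenization, arXiv:2604.13912.
\bibitem{CCS} M.~Colombo, G.~Crippa and M.~Sorella, Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence, \emph{Ann. PDE} 9 (2023).
\bibitem{Corrsin} S.~Corrsin, On the spectrum of isotropic temperature fluctuations in an isotropic turbulence, \emph{J. Appl. Phys.} 22 (1951), 469--473.
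\bibitem{DEIJ} T.~D.~Drivas, T.~M.~Elgindi, G.~Iyer and I.-J.~Jeong, Anomalous dissipation in passive scalar transport, \emph{Arch. Ration. Mech. Anal.} 243 (2022), 1151--1180.
\bibitem{EL} T.~M.~Elgindi and K.~Liss, Norm growth, non-uniqueness, and anomalous dissipation in passive scalars, \emph{Arch. Ration. Mech. Anal.} 248 (2024).
\bibitem{JS} C.~J.~P.~Johansson and M.~Sorella, Anomalous dissipation via spontaneous stochasticity with a two-dimensional autonomous velocity field, arXiv:2409.03599.
\bibitem{LLT} K.~L.~Liss, K.~Luan and C.~Tan, Sharpness of the Osgood threshold for anomalous dissipation and non-uniqueness in passive scalar transport, arXiv:2611.24784.
\bibitem{Obukhov} A.~M.~Obukhov, Structure of the temperature field in a turbulent flow, \emph{Izv. Akad. Nauk SSSR Ser. Geogr. Geofiz.} 13 (1949), 58--69.
\bibitem{Peano} G.~Peano, Sur une courbe, qui remplit toute une aire plane, \emph{Math. Ann.} 36 (1890), 157--160.
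\bibitem{Rowan} K.~Rowan, On anomalous diffusion in the Kraichnan model and correlated-in-time variants, \emph{Arch. Ration. Mech. Anal.} 248 (2024).
\bibitem{Whitney} H.~Whitney, A function not constant on a connected set of critical points, \emph{Duke Math. J.} 1 (1935), 514--517.
\end{thebibliography}

\end{document}
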